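\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,dx}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Gradient Regularity for Scalar Variational Problems\\ without Ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scalar minimizers $u$ of
\[
w\mapsto\int_\Omega F(x,Dw)\dx,\qquad |z|^p\lesssim F(x,z)\lesssim(1+|z|)^p,\quad p>1,
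\]
with H\"older dependence on $x$, satisfy $\exp(|Du|^\gamma)\in L^1_{\loc}$ for some $\gamma>0$. No ellipticity is needed. A modulus of convexity $\omega$ guarantees their Lipschitz continuity if and only if $\int_0^1\log\log(e/\omega(t))\,dt<\infty$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine how much of Schauder and Calder\'on-Zygmund theory survives for scalar variational integrals with standard growth when ellipticity is dropped, and we find the exact amount of convexity that restores Lipschitz estimates. The basic model is
\begin{equation}\label{model}
w\mapsto\int_\Omega\mathfrak c(x)G(Dw)\dx,\qquad \nu|z|^p\le G(z)\le L(1+|z|)^p .
\end{equation}
Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge2$, $1<p<\infty$, $0<\nu\le1\le L$, and competitors are real valued. A function $u\in W^{1,p}_{\loc}(\Omega)$ is a local minimizer if, on every ball $B\Subset\Omega$, it minimizes the functional in $u+W^{1,p}_0(B)$.

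Giaquinta \& Giusti \cite{GG} proved in 1982 that the growth condition alone makes minimizers H\"older continuous with some small exponent, and puts their gradients in $L^{p+\eps}_{\loc}$. For measurable coefficients one cannot expect more. The question considered here is whether one can do better when $\mathfrak c(\cdot)$ is regular, still assuming nothing else on $G(\cdot)$. To our knowledge this has remained open even when $\mathfrak c(\cdot)\equiv1$ and $G(\cdot)$ is smooth and strictly convex. The difficulty is that the growth of $G(\cdot)$ gives no pointwise control on the eigenvalues of $\partial_{zz}G(\cdot)$, neither from below nor from above.

The available improvements of \cite{GG} use additional structure. Chipot \& Evans \cite{CE} obtained Lipschitz bounds when the Hessian converges at infinity to an elliptic form. Fonseca \& Fusco \cite{FF} and Fonseca, Fusco \& Marcellini \cite{FFM} removed differentiability, but kept the convexity of $|z|^p$, at least for large $|z|$. For continuous coefficients, convexity of this kind gives H\"older continuity with every exponent below one \cite{CFP}. Dolzmann \& Kristensen \cite{DK} proved higher integrability for integrands that are asymptotic to a regular one. Among integrands degenerating on unbounded sets, the autonomous orthotropic ones have Lipschitz minimizers by work of Bousquet, Brasco, Leone \& Verde \cite{BBLV}; see Lee, Ok \& Stroffolini \cite{LOS} for general growth.

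The two results closest to ours are recent. Koch \& Sch\"affner \cite{KS} proved $L^q$-gradient estimates under the weakened, but still quantitative, monotonicity conditions that arise in the homogenization of the $p$-Laplacian. Ok \cite{Ok} proved $W^{1,q}$-regularity for every $q<\infty$ for autonomous convex integrands depending only on $|z|$. These papers also cover nonvariational equations and systems, respectively, which we do not consider. For scalar minimizers we show that every structure assumption can be removed. We abbreviate
\[
M(B):=\Big(\fint_B(1+|Du|)^p\dx\Big)^{1/p}.
\]

\begin{theorem}[Almost Lipschitz regularity from growth alone]\label{t1}
Let $u$ be a local minimizer of \eqref{model}, where $G(\cdot)$ is continuous, $\nu\le\mathfrak c(\cdot)\le L$ and $[\mathfrak c]_{0,\alpha}\le L$ for some $\alpha\in(0,1]$. There are $c\ge1$ and $\gamma>0$, depending only on $n,p,\nu,L,\alpha$, such that for every ball $B\equiv B_R\Subset\Omega$ with $R\le1$
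\begin{equation}\label{exp}
\fint_{B/2}\exp\Big[\Big(\frac{|Du|}{cM(B)}\Big)^\gamma\Big]\dx\le c
\end{equation}
and
\begin{equation}\label{loglip}
|u(x)-u(y)|\le cM(B)|x-y|\log^{1/\gamma}\Big(\frac{eR}{|x-y|}\Big)\qquad\text{for distinct }x,y\in B/4 .
\end{equation}
In particular, $u\in W^{1,q}_{\loc}(\Omega)$ for every $q<\infty$.
\end{theorem}

\subsection{General statements}

Theorem \ref{t1} follows, by relaxation, from a result on functionals
\begin{equation}\label{general}
w\mapsto\int_\Omega F(x,Dw)\dx ,
\end{equation}
where $F\colon\Omega\times\R^n\to[0,\infty)$ is continuous and
\begin{equation}\label{ass}
\begin{cases}
\ z\mapsto F(x,z)\ \text{is convex}\\
\ \nu|z|^p\le F(x,z)\le L(1+|z|)^p\\
\ |F(x,z)-F(y,z)|\le L|x-y|^\alpha(1+|z|)^p
\end{cases}
\end{equation}
for all $x,y\in\Omega$ and $z\in\R^n$, with $\alpha\in(0,1]$. We set $\data:=(n,p,\nu,L,\alpha)$. Strict convexity is measured by
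\[
\DD(x,z,\xi):=F(x,z)+F(x,\xi)-2F\Big(x,\frac{z+\xi}2\Big).
\]
Given a non-decreasing function $\omega\colon(0,1]\to(0,1]$, we say that $F(\cdot)$ has \emph{modulus of convexity} $\omega$ if
\begin{equation}\label{conv}
\DD(x,z,\xi)\ge\nu\,\omega\Big(\frac{|z-\xi|}{1+|z|+|\xi|}\Big)(1+|z|+|\xi|)^{p-2}|z-\xi|^2\qquad\text{for }x\in\Omega,\ z\ne\xi .
\end{equation}
Constant $\omega$ corresponds to the non-degenerate $p$-Laplacian. Powers of $t$ cover orthotropic integrands.

\begin{theorem}[Schauder type bounds without ellipticity]\label{t2}
Let $u$ be a local minimizer of \eqref{general} under assumptions \eqref{ass}, and let $B\equiv B_R\Subset\Omega$ with $R\le1$. Then \eqref{exp} and \eqref{loglip} hold with $c,\gamma$ depending only on $\data$. If in addition \eqref{conv} holds with
\begin{equation}\label{lev}
\int_0^1\log\log\frac e{\omega(t)}\,dt<\infty,
\end{equation}
then
\begin{equation}\label{lip}
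\|Du\|_{L^\infty(B/2)}\le c(\data,\omega)\,M(B).
\end{equation}
\end{theorem}

Both parts are sharp, already for smooth radial integrands in the plane, and for the classical Schauder problem
\begin{equation}\label{schauder}
\diver\partial_zG(Du)=\diver H,\qquad H\in C^{0,\alpha}(\R^n;\R^n).
\end{equation}

\begin{theorem}[Sharpness]\label{t3}
Let $n\ge2$, $p>1$, $\alpha\in(0,1)$ and $\Omega=B_1(0)$. In each of the two cases below there are a radial function $G\in C^\infty(\R^n)$ with $\partial_{zz}G>0$, a field $H$, and a weak solution $u\in W^{1,p}(\Omega)$ to \eqref{schauder}, such that $F(x,z):=G(z)-H(x)\cdot z$ satisfies \eqref{ass} for some $\nu,L$, and $u$ is a local minimizer of \eqref{general}.
\begin{enumerate}
\item[\rm(a)] Given $\gamma>0$, one can arrange that $\exp(|Du|^\gamma)\notin L^1_{\loc}(\Omega)$.
\item[\rm(b)] Given any non-decreasing $\omega\colon(0,1]\to(0,1]$ violating \eqref{lev}, one can arrange that \eqref{conv} holds, that $\partial_zG(z)=(1+o(1))|z|^{p-2}z$ as $|z|\to\infty$, and that $Du\notin L^\infty_{\loc}(\Omega;\R^n)$.
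\end{enumerate}
\end{theorem}

Thus \eqref{lev} is necessary and sufficient, for every $n\ge2$, $p>1$ and $\alpha\in(0,1)$. For instance, $\omega(t)=\exp(-\exp(t^{-a}))$ guarantees Lipschitz continuity exactly when $a<1$. On the other hand, the nonlinear Calder\'on-Zygmund theory started by Iwaniec \cite{Iw} needs no strict convexity at all.

\begin{theorem}[Calder\'on-Zygmund estimates without ellipticity]\label{t4}
Assume \eqref{ass}$_{1,2}$ and
\[
|F(x,z)-F(y,z)|\le\vartheta(|x-y|)(1+|z|)^p,
\]
where $\vartheta$ is non-decreasing and $\vartheta(0+)=0$. Let $p<q<\infty$, $H\in L^{q/(p-1)}_{\loc}(\Omega;\R^n)$, and let $u$ be a local minimizer of $w\mapsto\int_\Omega[F(x,Dw)-H\cdot Dw]\dx$. Then
\[
\Big(\fint_B|Du|^q\dx\Big)^{1/q}\le cM(4B)+c\Big(\fint_{4B}|H|^{q/(p-1)}\dx\Big)^{1/q}
\]
whenever $4B\Subset\Omega$ and $B$ has radius at most $R_0$. Here $c\equiv c(n,p,q,\nu,L)$, and $R_0>0$ depends also on $\vartheta$.
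\end{theorem}

\begin{remark}
The examples in Theorem \ref{t3} use the dependence on $x$, and they need $\alpha<1$. We do not know whether \eqref{lip} can fail for an autonomous convex integrand with $p$-growth.
\end{remark}

\subsection{Techniques}

Our starting point is the idea that De Filippis \& Mingione used in \cite{DM1} for double phase problems at nearly linear growth; see also \cite{DM2,DM3}. They do not perturb $C^{1,\beta}$-estimates. They treat H\"older continuity of coefficients as fractional differentiability, prove fractional Caccioppoli inequalities on level sets of a function of the gradient, and run De Giorgi's iteration while tracking the constants created by the loss of ellipticity. We follow this plan. In \cite{DM1}, however, the Caccioppoli inequality is inherited from solutions to frozen problems, which are differentiated. Here the frozen problems are no easier than the original one, so a different source for the inequality is needed.

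We first test the Euler-Lagrange system with truncations of $u(x+h)-u(x)$. Such test functions belong to the Hilbert-Haar theory \cite[Chapter 1]{Giu}, and nonlinear functions of finite differences are used in \cite{BLS,DM3}. The outcome, Lemma \ref{cacc}, bounds the Weierstrass excess between $Du(x)$ and $Du(x+h)$, but only for pairs of points between which $u$ has a large slope. The excess may vanish for very different gradients, so this does not control a fractional Sobolev norm.

The new ingredient replaces the embedding theorem by a stopping time argument. From a point where $|Du|$ is large we move along a ray, in a direction close to that of the \emph{flux}, until the mean slope first drops to a prescribed level. All the points passed are admissible in Lemma \ref{cacc}. Moreover, convexity and growth alone force a definite amount of excess on the way (Lemma \ref{sep1}). This gives a superlinear De Giorgi recursion, at the price of multiplying the level by a constant at each step, and \eqref{exp} follows. Under \eqref{conv} the $j$-th factor can be lowered to $(1+d_j)^2$, at the price of a power of $1/\omega(d_j/13)$. The recursion tolerates doubly exponential constants, which explains \eqref{lev}. The same integral appears in Levinson's theorem on analytic functions \cite{Le}, and our choice of the numbers $d_j$ is in the spirit of Domar's proof of it \cite{Do}.

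The examples show that these losses really occur. The graph of the flux is a staircase, which $Du$ climbs through nested thin layers of alternating orientation. The construction is reminiscent of Faraco's staircase laminates \cite{Fa}. Non-Lipschitz minimizers of nonconvex vectorial problems with quadratic growth were found in \cite{DKZ}.

\section{Preliminaries}

\subsection{Notation}

The letter $c$ stands for a constant not smaller than one, which may change from line to line. If $B$ is a ball, $tB$ is the concentric ball dilated by $t$, and $B/t:=(1/t)B$. Averages are written $(w)_B=\fint_Bw\dx$. We put $\tau_hw(x):=w(x+h)-w(x)$, $t_+:=\max\{t,0\}$ and $p':=p/(p-1)$. The subdifferential of $F(x,\cdot)$ at $z$ is $\partial F(x,z)$. By \eqref{ass}$_{1,2}$,
\begin{equation}\label{subg}
|\sigma|\le2^pL(1+|z|)^{p-1}\qquad\text{for }\sigma\in\partial F(x,z),
\end{equation}
as one sees from the subgradient inequality at $z+(1+|z|)\sigma/|\sigma|$.

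\subsection{Auxiliary results}

In the next two lemmas $F(\cdot)$ satisfies \eqref{ass}$_{1,2}$, and $u\in W^{1,p}(B)$ minimizes \eqref{general} in $u+W^{1,p}_0(B)$ for a ball $B$. The first one is the classical De Giorgi type estimate for minima \cite{GG}, \cite[Chapter 7]{Giu}, combined with Poincar\'e's inequality.

\begin{lemma}\label{osc}
The function $u$ is continuous in $B$, and $\osc_{B_\rho}u\le c_*\rho\,M(B_{2\rho})$ for all concentric balls $B_\rho\subset B_{2\rho}\subset B$, where $c_*\equiv c_*(n,p,\nu,L)\ge1$.
\end{lemma}

The second one is a standard fact from convex duality.

\begin{lemma}\label{dual}
There is $V\in L^{p'}(B;\R^n)$ such that $\diver V=0$ in $B$ and $V(x)\in\partial F(x,Du(x))$ for a.e. $x\in B$.
\end{lemma}

\begin{proof}
The functional $I(Z):=\int_BF(x,Z)\dx$ is convex and continuous on $L^p(B;\R^n)$. Its directional derivative at $Du$ is sublinear, continuous, and non-negative on $X:=\{D\varphi:\varphi\in W^{1,p}_0(B)\}$. By the Hahn-Banach theorem it dominates a linear functional vanishing on $X$. This is represented by some $V\in L^{p'}$, and $I(Z)\ge I(Du)+\int_BV\cdot(Z-Du)\dx$ for all $Z$. To conclude, take $Z=\xi\in\mathbb Q^n$ on an arbitrary measurable set and $Z=Du$ elsewhere.
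\end{proof}

\begin{lemma}\label{iter}
Let $\beta>0$, $C_j\ge1$ and $Y_j\ge0$ satisfy $Y_{j+1}\le C_jY_j^{1+\beta}$ for $j\ge0$. Assume that $\Sigma:=\sum_{j\ge0}(1+\beta)^{-j-1}\log C_j<\infty$ and $Y_0\le e^{-1-\Sigma}$. Then $Y_j\le\exp(-(1+\beta)^j)$ for every $j$.
\end{lemma}

\begin{proof}
By induction, $(1+\beta)^{-j}\log Y_j\le\log Y_0+\sum_{i<j}(1+\beta)^{-i-1}\log C_i\le-1$.
\end{proof}

For Theorem \ref{t4} only, we need the following special case of Shen's real variable theorem \cite[Section 4.2]{Sh}, which originates in \cite{CP}.

\begin{lemma}\label{shen}
Let $2<m<m_1<\infty$ and $N\ge1$. There are $\eta_0>0$ and $c$, depending only on $n,m,m_1,N$, with the following property. Let $\Phi\in L^2(4B_0)$ and $f\in L^m(4B_0)$ for a ball $B_0$. Suppose that for every ball $B\subset2B_0$ with $|B|\le4^{-n}|B_0|$ there are measurable functions $\Phi_B,R_B$ such that $|\Phi|\le|\Phi_B|+|R_B|$ on $2B$ and
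\begin{gather*}
\Big(\fint_{2B}|R_B|^{m_1}\dx\Big)^{1/m_1}\le N\Big(\fint_{4B}\Phi^2\dx\Big)^{1/2},\\
\Big(\fint_{2B}\Phi_B^2\dx\Big)^{1/2}\le\Big(\fint_{4B}f^2\dx\Big)^{1/2}+\eta_0\Big(\fint_{4B}\Phi^2\dx\Big)^{1/2}.
\end{gather*}
Then $(\fint_{B_0}|\Phi|^m\dx)^{1/m}\le c(\fint_{4B_0}\Phi^2\dx)^{1/2}+c(\fint_{4B_0}|f|^m\dx)^{1/m}$.
\end{lemma}

\section{Convex integrands and their excess}

In this section $F(\cdot)$ satisfies \eqref{ass}$_{1,2}$, and constants depend only on $n,p,\nu,L$. For $\sigma\in\partial F(x,z)$, the Weierstrass excess is
\[
\EE(x,z,\sigma;\xi):=F(x,\xi)-F(x,z)-\sigma\cdot(\xi-z).
\]
It is convex in $\xi$ and vanishes at $\xi=z$. The subgradient inequality at $(z+\xi)/2$ gives
\begin{equation}\label{ED}
\EE(x,z,\sigma;\xi)\ge\DD(x,z,\xi)\ge0 .
\end{equation}

\begin{definition}\label{sep}
Let $\lambda\in(0,1]$. Two levels $0<\kappa\le\ell$ are \emph{$\lambda$-separated} if, whenever $x\in\Omega$, $|z|>\ell$ and $\sigma\in\partial F(x,z)$, there is a spherical cap $\mathcal C\subset\mathbb S^{n-1}$ with $\mathcal H^{n-1}(\mathcal C)\ge\lambda$ such that
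\[
e\in\mathcal C,\quad\xi\in\R^n,\quad\xi\cdot e\le\kappa\qquad\Longrightarrow\qquad\EE(x,z,\sigma;\xi)\ge\lambda|z|^p .
\]
\end{definition}

Taking $\xi=z$ shows that in this case $z\cdot e>\kappa$ for every $e\in\mathcal C$. In the rest of the section we omit $x$ from the notation, and we fix $\eps\in(0,1/2]$ by
\begin{equation}\label{eps}
2^pL\eps^{p-1}=\nu/4 .
\end{equation}

\begin{lemma}\label{sep1}
There are $K\ge2$ and $\lambda_0\in(0,1]$ such that $2k$ and $Kk$ are $\lambda_0$-separated for every $k\ge1$.
\end{lemma}

\begin{proof}
Let $m:=|z|>Kk$ and $\sigma\in\partial F(z)$. We take $K$ so large that $\nu K^p\ge2L$ and $\eps K\ge1$. Then $\sigma\cdot z\ge F(z)-F(0)\ge\nu m^p/2$. Together with \eqref{subg}, this gives
\[
\nu m^{p-1}/2\le|\sigma|\le cm^{p-1}.
\]
The subgradient inequality at $\eps m\sigma/|\sigma|$ and \eqref{eps} yield
\[
\sigma\cdot z-F(z)\ge\eps m|\sigma|-L(2\eps m)^p\ge\frac{\eps\nu}4m^p .
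\]
Let $\mathcal C:=\{e\in\mathbb S^{n-1}:|e-\sigma/|\sigma||<\theta\}$ with $\theta\in(0,1)$. If $e\in\mathcal C$ and $\xi\cdot e\le2k$, Young's inequality gives
\[
\sigma\cdot\xi\le|\sigma|(2k+\theta|\xi|)\le\nu|\xi|^p+c(K^{-1}+\theta^{p'})m^p .
\]
Since $F(\xi)\ge\nu|\xi|^p$, we obtain
\[
\EE(z,\sigma;\xi)=[F(\xi)-\sigma\cdot\xi]+[\sigma\cdot z-F(z)]\ge\Big[\frac{\eps\nu}4-c(K^{-1}+\theta^{p'})\Big]m^p .
\]
It remains to choose $K$ large and $\theta$ small.
\end{proof}

\begin{lemma}\label{sep2}
Assume also \eqref{conv}. For $k\ge1$ and $d\in(0,1]$, the levels $(1+d)k$ and $(1+d)^2k$ are $\lambda$-separated with $\lambda=c^{-1}d^{n+1}\omega(d/13)$.
\end{lemma}

\begin{proof}
Let $m:=|z|>(1+d)^2k$ and $\mathcal C:=\{e\in\mathbb S^{n-1}:|e-z/m|<d/4\}$, so that $\mathcal H^{n-1}(\mathcal C)\ge d^{n-1}/c$. If $e\in\mathcal C$ and $\xi\cdot e\le(1+d)k$, then
\[
|z-\xi|\ge(z-\xi)\cdot e\ge\Big(1-\frac d4\Big)m-\frac m{1+d}\ge\frac{dm}4 .
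\]
The number $S:=1+|z|+|\xi|$ satisfies $m\le S\le3m+|z-\xi|$. Hence $|z-\xi|/S\ge d/13$. By \eqref{ED} and \eqref{conv}, $\EE(z,\sigma;\xi)\ge\nu(d/13)^2\omega(d/13)m^p$.
\end{proof}

\begin{lemma}\label{coarseconv}
For all $z,\xi\in\R^n$ we have $|z|^p\le c(1+|\xi|)^p+c\,\DD(z,\xi)$.
\end{lemma}

\begin{proof}
The function $\phi(t):=(1-t)F(\xi)+tF(z)-F((1-t)\xi+tz)$ is concave and non-negative on $[0,1]$. Therefore
\[
\DD(z,\xi)=2\phi(1/2)\ge\phi(\eps)\ge\eps\nu|z|^p-L(1+|\xi|+\eps|z|)^p\ge\frac{3\eps\nu}4|z|^p-2^pL(1+|\xi|)^p .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{sec4}

The proof is divided into six steps. The first four use only \eqref{ass}.

\subsection{Scaling}

Let $B=B_R(x_0)$. We replace $u$ and $F$ by $u(x_0+Rx)/R$ and $F(x_0+Rx,z)$. Since $R\le1$, this preserves \eqref{ass} and \eqref{conv}. We may thus assume that $B=B_1$, where $B_r:=B_r(0)$. We shall only use that $u\in W^{1,p}(B_1)$ minimizes the functional in $u+W^{1,p}_0(B_1)$. With $V$ as in Lemma \ref{dual}, we write
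\[
\EE(x;\xi):=\EE(x,Du(x),V(x);\xi),\qquad Y(k,r):=\frac1{k^p}\int_{B_r\cap\{|Du|>k\}}|Du|^p\dx .
\]
In Sections \ref{s42}--\ref{s44} we fix $k\ge1$, $d\in(0,1]$ and $1/2\le r<r+s\le1$. We abbreviate
\[
Y:=Y(k,r+s),\qquad\kappa:=(1+d)k,\qquad A_h:=\{x:\tau_hu(x)>\kappa|h|\}.
\]

\subsection{A fractional Caccioppoli inequality on level sets}\label{s42}

\begin{lemma}\label{cacc}
If $0<|h|\le s/4$, then
\[
\int_{B_r\cap A_h}\EE(x;Du(x+h))\dx\le\frac{c|h|^\alpha}{s\,d^p}\,k^pY,\qquad c\equiv c(\data).
\]
\end{lemma}

\begin{proof}
Take $\eta\in C^\infty_c(B_{r+s/2})$ with $0\le\eta\le1$, $\eta=1$ on $B_r$ and $|D\eta|\le4/s$. Let $\varphi:=\eta(\tau_hu-\kappa|h|)_+$. Testing $\diver V=0$ with $\varphi(\cdot-h)-\varphi$ gives
\begin{equation}\label{test}
\int_{A_h}\eta\,\tau_hV\cdot\tau_hDu\dx=-\int_{A_h}(\tau_hu-\kappa|h|)\,\tau_hV\cdot D\eta\dx .
\end{equation}
Put $P(x):=1+|Du(x)|+|Du(x+h)|+|\tau_hu(x)|/|h|$. With $z=Du(x)$ and $\xi=Du(x+h)$, the definition of the excess gives
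\[
\EE(x;\xi)+\EE(x+h;z)=\tau_hV\cdot\tau_hDu+[F(x,\xi)-F(x+h,\xi)]+[F(x+h,z)-F(x,z)] .
\]
Since $\EE\ge0$, \eqref{ass}$_3$ yields
\[
\EE(x;Du(x+h))\le\tau_hV\cdot\tau_hDu+2L|h|^\alpha P^p .
\]
Moreover, $|\tau_hV|\le cP^{p-1}$ by \eqref{subg}. Hence \eqref{test} implies
\begin{equation}\label{cacc1}
\int_{B_r\cap A_h}\EE(x;Du(x+h))\dx\le c\Big(|h|^\alpha+\frac{|h|}s\Big)\int_{B_{r+s/2}\cap A_h}P^p\dx .
\end{equation}
Let $W:=(|Du|-k)_+$ and $Q:=\tau_hu/|h|$. On $A_h$ we have $Q>(1+d)k$, so that almost everywhere there
\[
1\le k\le Q\le\frac2d(Q-k)\le\frac2d\int_0^1W(x+th)\,dt,\qquad P\le4Q+W(x)+W(x+h).
\]
By Jensen's inequality and Fubini's theorem, the last integral in \eqref{cacc1} is at most $cd^{-p}\int_{B_{r+s}}W^p\dx\le cd^{-p}k^pY$. Finally, $|h|^\alpha+|h|/s\le2|h|^\alpha/s$.
\end{proof}

\subsection{Slopes at a coarse scale}

Assume $Y>0$. With $c_*$ as in Lemma \ref{osc}, define $\rho_0$ and $\rho$ by
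\begin{equation}\label{rho}
|B_{\rho_0}|=\frac{2Y}d,\qquad\rho:=\frac{12c_*\rho_0}d .
\end{equation}
Note that $\rho^\alpha\le cd^{-2}Y^{\alpha/n}$.

\begin{lemma}\label{slope}
If $\rho\le s/4$, then $|u(x+\rho e)-u(x)|\le\kappa\rho$ for all $x\in B_r$ and $e\in\mathbb S^{n-1}$.
\end{lemma}

\begin{proof}
Let $y\in B_{r+\rho}$. Then $B_{2\rho_0}(y)\subset B_{r+s}$, and \eqref{rho} gives
\[
\fint_{B_{2\rho_0}(y)}|Du|^p\dx\le k^p+\frac{k^pY}{|B_{\rho_0}|}\le2k^p,\qquad
\fint_{B_{\rho_0}(y)}|Du|\dx\le k+\frac{kY}{|B_{\rho_0}|}=\Big(1+\frac d2\Big)k .
\]
Set $\bar u(y):=(u)_{B_{\rho_0}(y)}$. The first inequality and Lemma \ref{osc} give $|u-\bar u|\le3c_*k\rho_0=dk\rho/4$ on $B_{r+\rho}$. The second one shows that $\bar u$ is $(1+d/2)k$-Lipschitz there. Thus $|u(x+\rho e)-u(x)|\le(1+d/2)k\rho+dk\rho/2=\kappa\rho$.
\end{proof}

\subsection{Stopping times along rays}\label{s44}

\begin{proposition}\label{step}
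If $\kappa=(1+d)k$ and $\ell$ are $\lambda$-separated, then
\begin{equation}\label{recursion}
Y(\ell,r)\le\frac{c}{\lambda^2d^{p+2}s}\,Y(k,r+s)^{1+\alpha/n},\qquad c\equiv c(\data).
\end{equation}
\end{proposition}

\begin{proof}
Since $Y(\ell,r)\le Y$, we may assume $Y>0$. If $\rho>s/4$, then $4\rho^\alpha/s\ge1$, and \eqref{recursion} follows from $Y(\ell,r)\le4\rho^\alpha Y/s$. So let $\rho\le s/4$.

Recall that $u$ is a continuous Sobolev function. For each $e$, the following properties hold for a.e. $x\in B_r$:
\begin{itemize}
\item $t\mapsto Du(x+te)$ is integrable on $(0,\rho)$;
\item $u(x+te)-u(x)=\int_0^tDu(x+t'e)\cdot e\,dt'$ for all $t\in[0,\rho]$;
\item $(u(x+te)-u(x))/t\to Du(x)\cdot e$ as $t\to0+$.
\end{itemize}
By Fubini's theorem, for a.e. $x\in B_r$ they hold for a.e. $e$. Fix such an $x$, with $|Du(x)|>\ell$ and $V(x)\in\partial F(x,Du(x))$. Let $\mathcal C$ be the cap given by Definition \ref{sep}, and take $e\in\mathcal C$ with the three properties above.

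We have $Du(x)\cdot e>\kappa$, so that $u(x+te)-u(x)>\kappa t$ for small $t>0$. By Lemma \ref{slope} and continuity,
\[
T:=\min\{t\in(0,\rho]:u(x+te)-u(x)\le\kappa t\}
\]
exists and is positive. By construction, $x\in A_{te}$ for $0<t<T$. The vector $\bar\xi:=T^{-1}\int_0^TDu(x+te)\,dt$ satisfies $\bar\xi\cdot e\le\kappa$. Definition \ref{sep} and Jensen's inequality now give
\[
\lambda|Du(x)|^p\le\EE(x;\bar\xi)\le\frac1T\int_0^T\EE(x;Du(x+te))\,dt\le\int_0^\rho\mathbf 1_{A_{te}}(x)\,\EE(x;Du(x+te))\,\frac{dt}t .
\]
We integrate over $e\in\mathcal C$. Since $\EE\ge0$, we find
\[
\lambda^2|Du(x)|^p\le\int_{\{|h|<\rho\}}\mathbf 1_{A_h}(x)\,\EE(x;Du(x+h))\,\frac{dh}{|h|^n}
\]
for a.e. $x\in B_r\cap\{|Du|>\ell\}$. Integrating in $x$ and using Lemma \ref{cacc}, we arrive at
\[
\lambda^2\ell^pY(\ell,r)\le\frac{c\,k^pY}{s\,d^p}\int_{\{|h|<\rho\}}|h|^{\alpha-n}\,dh\le\frac{c\rho^\alpha}{s\,d^p}\,k^pY .
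\]
As $k\le\ell$ and $\rho^\alpha\le cd^{-2}Y^{\alpha/n}$, this proves \eqref{recursion}.
\end{proof}

\subsection{Proof of \eqref{exp} and \eqref{loglip}}

Let $\beta:=\alpha/n$, $r_j:=1/2+2^{-j-1}$ and $M:=M(B_1)\ge1$. With $K$ as in Lemma \ref{sep1}, set $k_0:=c_0M$, $k_j:=K^jk_0$ and $Y_j:=Y(k_j,r_j)$. Proposition \ref{step}, used with $d=1$, gives
\[
Y_{j+1}\le c2^jY_j^{1+\beta}.
\]
Since $Y_0\le c_0^{-p}|B_1|$, Lemma \ref{iter} applies if $c_0\equiv c_0(\data)$ is large. Therefore
\begin{equation}\label{tail}
|B_{1/2}\cap\{|Du|>K^jk_0\}|\le Y_j\le\exp(-(1+\beta)^j).
\end{equation}
Define $\gamma$ by $K^\gamma=1+\beta/2$. Then
\[
\int_{B_{1/2}}\exp[(|Du|/k_0)^\gamma]\dx\le e|B_{1/2}|+\sum_{j\ge0}\exp\big((1+\beta/2)^{j+1}-(1+\beta)^j\big)\le c,
\]
which is \eqref{exp}.

Next, let $x,y\in B_{1/4}$ and $t:=|x-y|>0$. If $t>1/8$, then \eqref{loglip} follows from Lemma \ref{osc} on $B_{1/2}$. Otherwise, let $j$ be the least integer with $(1+\beta)^j\ge n\log(1/t)$. By \eqref{tail},
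\[
\int_{B_{2t}(x)}|Du|^p\,dx'\le k_j^p(|B_{2t}|+Y_j)\le ck_j^pt^n .
\]
Also, $k_j\le k_0(1+\beta)^{j/\gamma}\le cM\log^{1/\gamma}(1/t)$. Lemma \ref{osc} on $B_t(x)$ gives \eqref{loglip}.

\subsection{Proof of \eqref{lip}}

Assume \eqref{conv} and \eqref{lev}, and define
\[
t_j:=\big|\{t\in(0,1]:\log(e/\omega(t))>(1+\beta/2)^j\}\big|,\qquad d_j:=\min\{1,13t_j+2^{-j}\}.
\]
Counting, for each $t$, the indices $j$ for which $t$ belongs to the above set, we get
\[
\sum_{j\ge0}t_j\le1+\frac1{\log(1+\beta/2)}\int_0^1\log\log\frac e{\omega(t)}\,dt<\infty .
\]
Hence $\sum_jd_j<\infty$. For each $j$, either $d_j=1$ or $d_j/13>t_j$. Since $\omega$ is non-decreasing, it follows that
\begin{equation}\label{omegaj}
\log\frac e{\omega(d_j/13)}\le(1+\beta/2)^j+\log\frac e{\omega(1/13)} .
\end{equation}
This time we take $k_0:=c_0M$, $k_{j+1}:=(1+d_j)^2k_j$, and again $Y_j:=Y(k_j,r_j)$. Lemma \ref{sep2} and Proposition \ref{step} give $Y_{j+1}\le C_jY_j^{1+\beta}$, where
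\[
C_j=c\,2^jd_j^{-2n-p-4}\,\omega(d_j/13)^{-2}.
\]
By \eqref{omegaj} and $d_j\ge2^{-j}$, we have $\log C_j\le c(\data,\omega)[j+(1+\beta/2)^j]$. So the series $\Sigma$ in Lemma \ref{iter} converges, and $Y_j\to0$ provided $c_0\equiv c_0(\data,\omega)$ is large. We conclude that
\[
\|Du\|_{L^\infty(B_{1/2})}\le\sup_jk_j\le c_0M\exp\Big(2\sum_{j\ge0}d_j\Big).
\]
This is \eqref{lip}, and the proof of Theorem \ref{t2} is complete. \qed

\section{Proof of Theorem \ref{t3}}

We construct $u$ and $H$ on $\R^2$. For $n>2$ we extend them independently of $x_3,\dots,x_n$, with $H_3=\dots=H_n=0$. Since $G(\cdot)$ is radial, \eqref{schauder} is preserved. The notation of this section is independent of that of Section \ref{sec4}. We write $Q_r:=(-r,r)^2$ and $e_1:=(1,0)$.

\subsection{A staircase integrand}

Fix $\bar d\ge1$ and an integer $N\ge17/(1-\alpha)$. Let $r_0\in(0,1/32)$ be small; its choice will depend only on $p$ and $\bar d$. For $k\ge1$ set
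\begin{equation}\label{scales}
\theta_k:=r_{k-1}^5,\qquad\delta_k:=r_{k-1}^N,\qquad r_k:=r_{k-1}^{N+7}.
\end{equation}
Let $\{d_j\}_{j\ge0}\subset(0,\bar d]$ be any non-increasing sequence with $\sum_jd_j=\infty$. Put
\[
a_0:=1,\qquad a_{j+1}:=(1+d_j)a_j,\qquad\Delta_j:=a_{j+1}-a_j,\qquad\Gamma_j:=a_{j+1}^{p-1}-a_j^{p-1}.
\]
Then $a_j\to\infty$ and $\Delta_{j+1}\le(1+\bar d)\Delta_j$. Moreover, $\Gamma_j/\Delta_j$ is comparable to $a_j^{p-2}$, with constants depending on $p$ and $\bar d$.

Let $\tilde g\colon[0,\infty)\to[0,\infty)$ be the continuous piecewise affine function with $\tilde g(s)=s$ on $[0,1]$ and with nodes
\begin{align*}
s_{2j}&:=a_j,&\tilde g(s_{2j})&:=a_j^{p-1},\\
s_{2j+1}&:=a_{j+1}-\delta_{2j+2}^3\Delta_j,&\tilde g(s_{2j+1})&:=a_j^{p-1}+\delta_{2j+1}^3\Gamma_j .
\end{align*}
With $s_{-1}:=0$, let $l_k:=s_k-s_{k-1}$, and let $\lambda_k$ be the slope of $\tilde g$ on $[s_{k-1},s_k]$. The odd pieces are almost flat and the even ones are steep:
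\begin{equation}\label{pieces}
\begin{cases}
\ \Delta_j/2\le l_k\le\Delta_j,\quad\delta_k^3\le\lambda_k\Delta_j/\Gamma_j\le2\delta_k^3&\text{if }k=2j+1\\
\ l_k=\delta_k^3\Delta_j,\quad\Gamma_j/2\le\lambda_kl_k\le\Gamma_j&\text{if }k=2j+2 .
\end{cases}
\end{equation}
For $k\ge0$ let $m_k:=\theta_{k+1}l_{k+1}$. By \eqref{pieces} we have $l_{k+1}\le(1+\bar d)r_k^{-3}l_k$. Hence, for small $r_0$,
\[
m_k\le\tfrac18\min\{l_k,l_{k+1}\}.
\]

We now round off the corners inside the disjoint intervals $J_k:=(s_k-m_k,s_k+m_k)$. On the half of $J_k$ where the slope is larger, we replace $\tilde g'$ by a smooth function with the same mean, equal to the smaller slope near $s_k$ and to the larger one near the other endpoint. In this way we get $g\in C^\infty([0,\infty))$ such that $g=\tilde g$ at the nodes and outside $\bigcup_kJ_k$, and
\[
\min\{\lambda_k,\lambda_{k+1}\}\le g'\le2\max\{\lambda_k,\lambda_{k+1}\}\qquad\text{on }J_k .
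\]
On $[a_j,a_{j+1}]$ we therefore have
\begin{equation}\label{gprop}
(1+d_j)^{1-p}\le\frac{g(s)}{s^{p-1}}\le(1+d_j)^{p-1},\qquad g'(s)\ge\frac{\eps_js^{p-2}}{c(p,\bar d)},\qquad\text{where }\eps_j:=\delta_{2j+3}^3 .
\end{equation}
Finally, define
\[
f(s):=\int_0^sg(t)\,dt,\qquad G(z):=f(|z|)+c_0,\qquad A(z):=\partial_zG(z)=g(|z|)\frac z{|z|},
\]
where $c_0$ will be chosen later. The function $G$ is smooth, since $g(s)=s$ near the origin. Its Hessian has the positive eigenvalues $g'(|z|)$ and $g(|z|)/|z|$.

\subsection{Climbing one step}

\begin{lemma}\label{climb}
There is $C\equiv C(p,\bar d)$ such that the following holds if $r_0\equiv r_0(p,\bar d)$ is small. For every $k\ge1$ there are $w_k\in C^\infty_c(Q_{r_{k-1}/2})$ and $H_k\in C^\infty_c(Q_{r_{k-1}/2};\R^2)$ such that $Z_k:=(s_{k-1}-m_{k-1})e_1+Dw_k$ satisfies
\[
Z_k=(s_k-m_k)e_1\ \text{ on }Q_{r_k},\qquad|Z_k|\le s_k,\qquad\diver A(Z_k)=\diver H_k,
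\]
and $\|H_k\|_{C^{0,\alpha}}\le C^kr_{k-1}$.
\end{lemma}

\begin{proof}
Write $r:=r_{k-1}$, $\theta:=\theta_k$, $\delta:=\delta_k$, $\lambda:=\lambda_k$ and $m:=m_{k-1}=\theta l_k$. In this proof, $\lesssim$ denotes inequality up to a factor $C^k$, with $C\equiv C(p,\bar d)$ independent of $r_0$. For example, $s_k+g(s_k)+\lambda l_k\lesssim1$. Since $r\le r_0^k$, any quantity which is $\lesssim r$ is at most one when $r_0$ is small.

\emph{Step 1: Crossing the corner.} Fix $\chi\in C^\infty_c(Q_{1/2})$ with $\chi=1$ on $Q_{1/4}$. Put $z_0:=(s_{k-1}-m)e_1$ and
\[
\varphi'(x):=3mx_1\chi(x/r),\qquad H':=A(z_0+D\varphi')-A(z_0).
\]
We have $|D\varphi'|+r|D^2\varphi'|\le cm$ with an absolute constant $c$. For small $r_0$ it follows that
\[
|z_0+D\varphi'|\le s_{k-1}+l_k/2\le s_k-m_k .
\]
On the ball $\{|z|\le s_k-m_k\}$ we have $|\partial_zA|\le2\max_{i\le k}\lambda_i$. By \eqref{scales} and \eqref{pieces}, $\lambda_i\lesssim r^{-3}$ for $i<k$, while $m+\lambda m\lesssim\theta=r^5$. Thus $|H'|+r|DH'|\lesssim r^2$, and
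\begin{equation}\label{H1}
\|H'\|_{C^{0,\alpha}}\lesssim r .
\end{equation}
On $Q_{r/4}$ we now have $z_0+D\varphi'=ae_1$, where $a:=s_{k-1}+2m$.

\emph{Step 2: A thin layer.} Let $b:=s_k-m_k-a\in(0,l_k)$. Fix $\psi\in C^\infty_c(-1/2,1/2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1/4,1/4]$. Define $\Psi\in C^\infty_c(-1,1)$ by
\[
\Psi'(t)=\psi(2t/\theta)-\theta\psi(2t-1).
\]
This is possible because the right-hand side has zero integral. We have
\[
-\theta\le\Psi'\le1,\qquad\Psi'=1\ \text{ on }[-\theta/8,\theta/8],\qquad|\Psi|+\theta|\Psi''|+\theta^2|\Psi'''|\le c .
\]
Take
\[
(h_1,h_2):=\begin{cases}(\delta r/4,\ r/4)&\text{if $k$ is odd}\\(r/4,\ \delta r/4)&\text{if $k$ is even}\end{cases}
\qquad\text{and}\qquad\mu:=h_1/h_2 .
\]
For odd $k$ we have $\mu=\delta$ and $\lambda\lesssim\delta^3$. For even $k$ we have $\mu=1/\delta$ and $b\lesssim\delta^3$. In both cases
\begin{equation}\label{small}
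b+\lambda b\lesssim1,\qquad b\mu+b\mu^2+\lambda b/\mu\lesssim\delta .
\end{equation}
With $y_i:=x_i/h_i$, define two functions in $C^\infty_c(Q_{r/4})$ by
\[
\varphi(x):=bh_1\Psi(y_1)\Psi'(y_2),\qquad v(x):=\lambda bh_2\Psi'(y_1)\Psi(y_2).
\]
The field $z=(z_1,z_2):=ae_1+D\varphi$ and the derivatives of $v$ are given by
\begin{align*}
z_1&=a+b\Psi'(y_1)\Psi'(y_2),&z_2&=b\mu\Psi(y_1)\Psi''(y_2),\\
\partial_2v&=\lambda(z_1-a),&\partial_1v&=\frac{\lambda b}\mu\Psi''(y_1)\Psi(y_2).
\end{align*}
In particular, $z=(a+b)e_1=(s_k-m_k)e_1$ on $Q_{\theta\delta r/32}\supset Q_{r_k}$.

We claim that
\begin{equation}\label{range}
1\le s_{k-1}+m\le z_1\le|z|\le s_k-m_k .
\end{equation}
The lower bound follows from $z_1\ge a-\theta b\ge a-m$. For the upper bound, we apply the elementary inequality $(\phi')^2\le2\|\phi''\|_{L^\infty}\phi$, valid for non-negative $\phi\in C^2(\R)$, to $\phi=1-\Psi'$. We also use
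\[
1-\Psi'(y_2)\le2[1-\Psi'(y_1)\Psi'(y_2)] .
\]
This is clear if $\Psi'(y_2)\ge0$, and otherwise it follows from $1+\theta\le2(1-\theta^2)$. We obtain
\[
z_2^2\le cb\mu^2\theta^{-2}(a+b-z_1).
\]
Since $b\mu^2\theta^{-2}\lesssim r^{N-10}\le r$, we get $z_2^2\le a+b-z_1$. Therefore $|z|\le z_1+z_2^2/(2z_1)\le a+b$, and \eqref{range} is proved.

\emph{Step 3: The error of the layer.} Define
\[
H'':=A(z)-A(ae_1)-(\partial_2v,-\partial_1v)\in C^\infty_c(Q_{r/4};\R^2).
\]
On $[s_{k-1}+m,s_k-m_k]$ the function $g$ is affine with slope $\lambda$. So \eqref{range} gives
\[
H''_1=-\frac{(g(a)-\lambda a)z_2^2}{|z|(|z|+z_1)},\qquad H''_2=\frac{g(|z|)z_2}{|z|}+\partial_1v,\qquad g(|z|)=g(a)+\lambda(z_1-a)+\frac{\lambda z_2^2}{|z|+z_1}.
\]
Let $\varrho:=\theta\delta r$, and consider the submultiplicative norm $\|\phi\|_*:=\|\phi\|_{L^\infty}+\varrho\|D\phi\|_{L^\infty}$. The bounds on $\Psi$ give
\[
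\|z_1-a\|_*\le cb,\qquad\|z_2\|_*\le\frac{cb\mu}\theta,\qquad\|\partial_1v\|_*\le\frac{c\lambda b}{\mu\theta}.
\]
By \eqref{small},
\[
\|z_2\|_*+\|\partial_1v\|_*\lesssim\delta\theta^{-1},\qquad(1+\lambda)\|z_2\|_*^2\le c(b+\lambda b)b\mu^2\theta^{-2}\lesssim\delta\theta^{-2}.
\]
Since $z_1\ge1$ and $\delta\theta^{-2}\le1$, the norms of $1/|z|$, $1/(|z|+z_1)$ and $g(|z|)$ are all $\lesssim1$. Also, $|g(a)-\lambda a|\lesssim1+\lambda$. It follows that $\|H''\|_*\lesssim\delta\theta^{-2}$. By interpolation,
\begin{equation}\label{H2}
\|H''\|_{C^{0,\alpha}}\le c\varrho^{-\alpha}\|H''\|_*\lesssim\delta^{1-\alpha}\theta^{-3}r^{-1}=r^{N(1-\alpha)-16}\le r .
\end{equation}

Finally, set $w_k:=\varphi'+\varphi$ and $H_k:=H'+H''$. Then
\[
A(Z_k)=A(z_0)+H_k+(\partial_2v,-\partial_1v),
\]
so that $\diver A(Z_k)=\diver H_k$. The estimate for $H_k$ follows from \eqref{H1} and \eqref{H2}.
\end{proof}

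\subsection{The singular solution}

We also require $Cr_0\le1/2$. Then $H:=\sum_{k\ge1}H_k$ converges in $C^{0,\alpha}$. Set
\[
u_k:=(1-m_0)x_1+w_1+\dots+w_k .
\]
By induction, $Du_k=Z_k$ on $Q_{r_{k-1}}$, while $u_k=u_{k-1}$ outside $Q_{r_{k-1}/2}$. Hence
\[
A(Du_k)-A(Du_{k-1})=A(Z_k)-A((s_{k-1}-m_{k-1})e_1)\qquad\text{on }\R^2,
\]
and therefore $\diver A(Du_k)=\diver(H_1+\dots+H_k)$.

Since $|Du_k|\le s_k\le(1+\bar d)^k$ and $r_k$ decays doubly exponentially, $u_k$ converges in $W^{1,p}_{\loc}(\R^2)$ to a weak solution $u$ of \eqref{schauder}. By convexity, $u$ is a local minimizer for $F(x,z)=G(z)-H(x)\cdot z$. By \eqref{gprop}, this integrand satisfies \eqref{ass} once $c_0$ is large. Finally, $Du=(s_k-m_k)e_1$ on $Q_{r_k}\setminus Q_{r_k/2}$. Taking $k=2j$ gives
\begin{equation}\label{large}
|Q_{r_{2j}}\cap\{|Du|\ge a_j/2\}|\ge r_{2j}^2=\exp\big(-2(N+7)^{2j}\log(1/r_0)\big).
\end{equation}
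In particular, $Du$ is essentially unbounded in every neighbourhood of the origin.

\subsection{Proof of (a)}

Choose $\bar d\ge1$ with $(1+\bar d)^\gamma>(N+7)^2$, and take $d_j\equiv\bar d$. Then $a_j=(1+\bar d)^j$, and $r_{2j}^2\exp((a_j/2)^\gamma)\to\infty$. By \eqref{large}, $\exp(|Du|^\gamma)$ is not integrable near the origin.

\subsection{Proof of (b)}

Take $\bar d=1$. This fixes $r_0$, and with it the numbers in \eqref{gprop}. They have the form $\eps_j=\exp(-c_1(N+7)^{2j})$, where $c_1\equiv c_1(p,\alpha)>0$. Now define
\[
t_j:=|\{t\in(0,1]:\omega(t)\le\eps_j\}|,\qquad d_j:=t_j/12 .
\]
The sequence $\{d_j\}$ is non-increasing, and it tends to zero because $\omega>0$. For each $t$, the number of indices $j$ with $\omega(t)\le\eps_j$ is at least $c^{-1}\log\log(e/\omega(t))-c$. As \eqref{lev} fails, $\sum_jd_j=\infty$; in particular, every $d_j$ is positive. So the construction applies. By \eqref{gprop}, $g(s)/s^{p-1}\to1$ as $s\to\infty$.

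It remains to verify \eqref{conv}, which is not affected by the linear term $H(x)\cdot z$. Let $z\ne\xi$ in $\R^n$, and put
\[
\bar s:=\frac{|z|+|\xi|}2,\quad\underline s:=\frac{|z+\xi|}2,\quad b:=\frac{\big||z|-|\xi|\big|}2,\quad S:=1+2\bar s,\quad t:=\frac{|z-\xi|}S .
\]
Then $\bar s^2-\underline s^2=|z-\xi|^2/4-b^2$, and
\begin{equation}\label{split}
\DD(x,z,\xi)=[f(\bar s+b)+f(\bar s-b)-2f(\bar s)]+2[f(\bar s)-f(\underline s)],
\end{equation}
where both brackets are non-negative.

\emph{Case 1: $b\le|z-\xi|/4$.} Since $g(s)$ is comparable to $s(1+s)^{p-2}$, we have
\[
2[f(\bar s)-f(\underline s)]\ge(\bar s-\underline s)\,g(\bar s/2)\ge c^{-1}S^{p-2}(\bar s^2-\underline s^2)\ge c^{-1}S^{p-2}|z-\xi|^2 .
\]
This suffices, because $\omega\le1$.

\emph{Case 2: $b>|z-\xi|/4$.} Let $J:=[\bar s-b/2,\bar s+b/2]\subset[\bar s/2,3\bar s/2]$. The first bracket in \eqref{split} equals
\[
\int_0^b[g(\bar s+y)-g(\bar s-y)]\,dy\ge\frac b2\int_Jg'\,ds .
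\]
So it is enough to prove
\begin{equation}\label{last}
\int_Jg'\,ds\ge c^{-1}\omega(t)S^{p-2}b .
\end{equation}
Note that $1+s$ is comparable to $S$ on $J$. We split $J$ by means of the intervals $[0,1]$ and $[a_j,a_{j+1}]$, $j\ge0$. At most two of these overlap $J$ without being contained in it. If those contained in $J$ have total length at least $b/3$, then \eqref{last} follows from $g(a_j)=a_j^{p-1}$. Otherwise, a single interval meets $J$ in length at least $b/3$. If it is $[0,1]$, then \eqref{last} follows from $g'\ge1/c$ on $[0,1]$. If it is $[a_j,a_{j+1}]$, then
\[
b/3\le d_ja_j\le d_jS,\qquad\text{and so}\qquad t<4b/S\le12d_j=t_j .
\]
Hence $\omega(t)\le\eps_j$, and \eqref{last} follows from \eqref{gprop}.

After decreasing $\nu$, this proves \eqref{conv}. The proof of Theorem \ref{t3} is complete. \qed

\section{Proof of Theorem \ref{t4}}

Let $B_0$ be a ball of radius at most $R_0\le1$, with $4B_0\Subset\Omega$. Let $B\subset2B_0$ be a ball with centre $x_0$ and $|B|\le4^{-n}|B_0|$. Then $4B\subset4B_0$, and $4B$ has radius at most $R_0$. By direct methods, there is a minimizer $v$ of $w\mapsto\int_{4B}F(x_0,Dw)\dx$ in $u+W^{1,p}_0(4B)$. Minimality gives $\fint_{4B}|Dv|^p\dx\le cM(4B)^p$. The proof of \eqref{exp} applies to $v$ on $4B$, with $\alpha=1$. It yields
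\begin{equation}\label{cz1}
\Big(\fint_{2B}(1+|Dv|)^{2q}\dx\Big)^{1/(2q)}\le c(n,p,q,\nu,L)\,M(4B).
\end{equation}
We compare $v$ with $(u+v)/2$, and then $u$ with $v$. For every $\eps\in(0,1)$ we get
\begin{align}
\fint_{4B}\DD(x_0,Du,Dv)\dx&\le\fint_{4B}[F(x_0,Du)-F(x_0,Dv)]\dx\notag\\
&\le c\,\vartheta(R_0)M(4B)^p+\fint_{4B}H\cdot(Du-Dv)\dx\notag\\
&\le c[\vartheta(R_0)+\eps]M(4B)^p+c(\eps)\fint_{4B}|H|^{p'}\dx .\label{cz2}
\end{align}
Let $\Phi:=(1+|Du|)^{p/2}$. By Lemma \ref{coarseconv}, $\Phi\le\Phi_B+R_B$, where
\[
\Phi_B:=c\,\DD(x_0,Du,Dv)^{1/2},\qquad R_B:=c(1+|Dv|)^{p/2}.
\]
We apply Lemma \ref{shen} with $m=2q/p$ and $m_1=4q/p$. Its first hypothesis is \eqref{cz1}, and this determines $\eta_0$. Its second hypothesis follows from \eqref{cz2} when $\eps$ and $R_0$ are small, with $f:=c|H|^{p'/2}$. The conclusion of Lemma \ref{shen} is the estimate in Theorem \ref{t4}. \qed

\section{Theorem \ref{t1} and model examples}

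We show more generally that \eqref{exp} and \eqref{loglip} hold for every continuous $F(\cdot)$ satisfying \eqref{ass}$_{2,3}$, convex or not. Theorem \ref{t1} is the case $F(x,z)=\mathfrak c(x)G(z)$.

Let $F^{**}(x,\cdot)$ be the convex envelope of $F(x,\cdot)$. It satisfies \eqref{ass}$_{1,2}$. With $\eps:=|x-y|^\alpha$, assumptions \eqref{ass}$_{2,3}$ give
\[
F(x,\cdot)\le(1+c\eps)F(y,\cdot)+c\eps .
\]
This inequality passes to the convex envelopes. Hence $F^{**}$ satisfies \eqref{ass}$_3$, with a larger constant $L$.

The relaxation theorem \cite[Section 9.2]{Da} states that, for a Carath\'eodory integrand satisfying \eqref{ass}$_2$ and scalar competitors, the integrals of $F$ and $F^{**}$ have the same infimum on $u+W^{1,p}_0(B)$. If $u$ is a local minimizer for $F$ and $B\Subset\Omega$, it follows that
\[
\int_BF^{**}(x,Du)\dx\le\int_BF(x,Du)\dx=\inf_{w\in u+W^{1,p}_0(B)}\int_BF^{**}(x,Dw)\dx .
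\]
So $u$ is a local minimizer for $F^{**}$, and Theorem \ref{t2} applies. \qed

\medskip

As an example for \eqref{lip}, consider the orthotropic functional
\[
w\mapsto\int_\Omega\sum_{i=1}^n\mathfrak c_i(x)|D_iw|^p\dx,\qquad\nu\le\mathfrak c_i(\cdot)\le L,\quad\mathfrak c_i\in C^{0,\alpha}(\Omega).
\]
For real $a\ne b$, the quantity $|a|^p+|b|^p-2|(a+b)/2|^p$ is bounded below by a positive multiple of $|a-b|^p$ if $p\ge2$, and of $(|a|+|b|)^{p-2}|a-b|^2$ if $p<2$. Thus \eqref{conv} holds with $\omega(t)=t^{(p-2)_+}$ and a smaller $\nu$. Local minimizers are therefore locally Lipschitz for all $p>1$ and $\alpha>0$. This extends the interior estimate of \cite{BBLV} for orthotropic $p$-harmonic functions to H\"older coefficients.

Finally, the restriction to scalar competitors cannot be removed from Theorems \ref{t1}, \ref{t2} and \ref{t4}. In the vectorial case, smooth uniformly convex autonomous integrals with quadratic growth can have unbounded minimizers \cite{SY}.

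\begin{thebibliography}{99}

\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone, A. Verde, On the Lipschitz character of orthotropic $p$-harmonic functions. \emph{Calc. Var. Partial Differential Equations} 57 (2018), no. 88.

\bibitem{BLS} L. Brasco, E. Lindgren, A. Schikorra, Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case. \emph{Adv. Math.} 338 (2018), 782--846.

\bibitem{CP} L. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form. \emph{Comm. Pure Appl. Math.} 51 (1998), 1--21.

\bibitem{CE} M. Chipot, L. C. Evans, Linearisation at infinity and Lipschitz estimates for certain problems in the calculus of variations. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 102 (1986), 291--303.

\bibitem{CFP} G. Cupini, N. Fusco, R. Petti, H\"older continuity of local minimizers. \emph{J. Math. Anal. Appl.} 235 (1999), 578--597.

\bibitem{Da} B. Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed. Springer, 2008.

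\bibitem{DM1} C. De Filippis, G. Mingione, Regularity for double phase problems at nearly linear growth. \emph{Arch. Ration. Mech. Anal.} 247 (2023), no. 85.

\bibitem{DM2} C. De Filippis, G. Mingione, Nonuniformly elliptic Schauder theory. \emph{Invent. Math.} 234 (2023), 1109--1196.

\bibitem{DM3} C. De Filippis, G. Mingione, The sharp growth rate in nonuniformly elliptic Schauder theory. \emph{Duke Math. J.} (2025); arXiv:2401.07160.

\bibitem{DK} G. Dolzmann, J. Kristensen, Higher integrability of minimizing Young measures. \emph{Calc. Var. Partial Differential Equations} 22 (2005), 283--301.

\bibitem{DKZ} G. Dolzmann, J. Kristensen, K. Zhang, BMO and uniform estimates for multi-well problems. \emph{Manuscripta Math.} 140 (2013), 83--114.

\bibitem{Do} Y. Domar, On the existence of a largest subharmonic minorant of a given function. \emph{Ark. Mat.} 3 (1957), 429--440.

\bibitem{Fa} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 889--909.

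\bibitem{FF} I. Fonseca, N. Fusco, Regularity results for anisotropic image segmentation models. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 24 (1997), 463--499.

\bibitem{FFM} I. Fonseca, N. Fusco, P. Marcellini, An existence result for a nonconvex variational problem via regularity. \emph{ESAIM Control Optim. Calc. Var.} 7 (2002), 69--95.

\bibitem{GG} M. Giaquinta, E. Giusti, On the regularity of the minima of variational integrals. \emph{Acta Math.} 148 (1982), 31--46.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.

\bibitem{Iw} T. Iwaniec, Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators. \emph{Studia Math.} 75 (1983), 293--312.

\bibitem{KS} L. Koch, M. Sch\"affner, Regularity for monotone operators and applications to homogenization of $p$-Laplace type equations. arXiv:2504.18401.

\bibitem{LOS} M. Lee, J. Ok, B. Stroffolini, Lipschitz regularity for orthotropic functionals with general growth. arXiv:2607.04773.

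\bibitem{Le} N. Levinson, \emph{Gap and Density Theorems}. Amer. Math. Soc. Colloq. Publ. 26, 1940.

\bibitem{Ok} J. Ok, Regularity of elliptic systems with Uhlenbeck structure. arXiv:2611.08635.

\bibitem{Sh} Z. Shen, \emph{Periodic Homogenization of Elliptic Systems}. Birkh\"auser, 2018.

\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.

\end{thebibliography}

\end{document}
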